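\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\adj}{adj}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{thme}{Theorem E}
\theoremstyle{definition}
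\newtheorem{df}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{cla}{Claim}

\begin{document}

\title[Parallel translation on limit spaces]{Parallel translation on Gromov--Hausdorff limits and Petrunin's uniqueness problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petrunin's parallel translation along a geodesic of an Alexandrov space is obtained by extracting subsequences, and it has been open since 1998 whether the outcome depends on them. It does. In every dimension $n\ge3$ there is a non-collapsed limit of positively curved spheres, all of whose points are regular, with a geodesic along which the construction yields every rotation of the normal space. No map satisfies the second variation formula at all scales along this geodesic.

In contrast, along almost every geodesic of a compact Alexandrov space the construction involves no choices, and it solves the equation of parallel translation of Sobolev calculus. On a compact $\RCD(K,N)$ space, that equation is shown to be uniquely solvable along a test plan of equi-Lipschitz curves exactly when almost every curve consists of regular points. Its solution is continuous in measure under non-collapsed Gromov--Hausdorff convergence. Along almost every geodesic it descends to a parallel translation in the limit of the tangent bundles with their Sasaki metrics.
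\end{abstract}

\maketitle

\section*{Introduction}

A Gromov--Hausdorff limit of Riemannian manifolds with a lower curvature bound retains much of their first order geometry, by the work of Burago, Gromov and Perelman \cite{BGP} for sectional curvature and of Cheeger and Colding \cite{CC} for Ricci curvature. Much less is known about the Levi-Civita connection. Nikolaev \cite{Nik} constructed parallel translation on spaces with two-sided curvature bounds. When there is only a lower bound, three substitutes have been proposed.

The first is due to Petrunin \cite{Pet98}. Let $p,q$ be interior points, at distance $\ell$, of a geodesic in an Alexandrov space of curvature $\ge\kappa$. He showed that any sequence of scales $\eps_j\to0$ has a subsequence for which an iterative construction produces an isometry $T:N_p\to N_q$ of the normal cones, and that $T$ satisfies the \emph{second variation formula}
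\begin{equation}\label{SV}\tag{SV}
d\big(\exp_p\eps_jv,\ \exp_q\eps_jTw\big)\le \ell+\eps_j^2\,I_\kappa(v,w)+o(\eps_j^2),
\end{equation}
where
\[
I_\kappa(v,w)=\frac{|v-w|^2}{2\ell}-\frac{\kappa\ell}{6}\big(|v|^2+\la v,w\ra+|w|^2\big).
\]
This formula underlies, for instance, the proof that Alexandrov spaces have Ricci curvature bounded below \cite{Pet11,ZZ}. For surfaces it holds at all scales, by Cao, Dai and Mei \cite{CDM}. Zhang and Zhu \cite[after Proposition 1.3]{ZZ} ask whether in higher dimensions $T$ can be chosen independently of the scales. The uniqueness of the construction is recorded as open by Lott \cite{Lott} and by Gigli and Pasqualetto \cite{GP}, and the recent work of Serres \cite{Ser} proceeds by making a selection among its outcomes.

The second substitute uses the Sobolev calculus of $\RCD$ spaces, and concerns almost every curve of a test plan. Gigli and Pasqualetto \cite{GP} introduced it, proved uniqueness in a suitable class, and expected existence to hold in general. Caputo, Gigli and Pasqualetto \cite{CGP} proved existence and uniqueness along flows of Sobolev vector fields on non-collapsed spaces. They left open whether their translation agrees with Petrunin's.

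The third is due to Sol\'orzano \cite{Sol}. He proved that if $M_i\to X$, then the tangent bundles with their Sasaki metrics subconverge to a submetry $\pi_\infty:E\to X$, and he took as parallel fields the \emph{horizontal} curves in $E$, those whose length is preserved by $\pi_\infty$. The corresponding limits of frame bundles are studied in \cite{SX,QT}. He asked how the fibers of $\pi_\infty$ are related to tangent cones, and suggested a comparison with Petrunin's translation.

This paper settles the uniqueness problem and relates the three notions. All base spaces are assumed compact. For an individual geodesic, the answer to the uniqueness problem is negative in every dimension in which it was open.

\begin{thma}[Theorem \ref{counter}]
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$ with $\sec>\kappa$. Arbitrarily $C^0$-close to $g$ there is a continuous metric $g_0$, which is a uniform limit of smooth metrics with $\sec>\kappa$, such that the Alexandrov space $(M,g_0)$ contains a geodesic with the following properties. For any two of its interior points $p,q$, at distance $\ell>0$:
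\begin{enumerate}
\item every orientation preserving linear isometry $N_p\to N_q$ is Petrunin's parallel translation for some sequence of scales;
\item for all unit vectors $v\in N_p$ and $w\in N_q$,
\[
\limsup_{\eps\to0}\frac{d(\exp_p\eps v,\exp_q\eps w)-\ell}{\eps^2}\ \ge\ \frac1\ell\ >\ I_\kappa(v,v).
\]
\end{enumerate}
In particular, no isometry $T$ satisfies \eqref{SV} for all sequences of scales.
\end{thma}

The normal connection of the geodesic is changed by about $1/k$ between the distances $e^{-k}$ and $e^{-k-1}$ from it. The negative curvature that this creates is absorbed by a cone-like bending of size $1/k^2$ in the normal directions. The total bending is finite, while the total twisting is not. Paying for a slow drift with summable positive curvature is familiar from examples with Ricci curvature bounds, such as those of Colding and Naber \cite{CN}. Logarithmic cut-offs also drive the flexibility lemma of B\"ar and Hanke \cite{BH}, which however keeps the $1$-jet of the metric fixed along the submanifold.

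Such geodesics turn out to be exceptional. A \emph{plan} is a probability measure on equi-Lipschitz curves whose positions have uniformly bounded densities. It is \emph{regular} if almost every curve consists of regular points. A \emph{parallel frame} along it is an orthonormal frame in which the derivative of $\nabla f$ is $\Hess f(\dot\gamma)$; see Definition \ref{framedef}.

\begin{thmb}[Theorem \ref{exist} and Corollary \ref{regplans}]
A plan on a compact $\RCD(K,N)$ space, $N<\infty$, has a parallel frame that is unique up to its initial value if and only if it is regular. This is the case for every plan on a non-collapsed space without boundary, and for the plan of all geodesics of an Alexandrov space.
\end{thmb}

In particular, the existence expected in \cite{GP} holds on compact non-collapsed spaces without boundary (Remark \ref{GPrem}). Write $P$ for the parallel translation defined by these frames.

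\begin{thmc}[Theorem \ref{aeunique}]
Let $X$ be a compact finite dimensional Alexandrov space. For almost every pair $(p,q)\in X\times X$, Petrunin's construction along the geodesic from $p$ to $q$ converges without passing to subsequences, and its outcome is $P$ for every sequence of scales. Moreover, $P$ satisfies \eqref{SV} at all scales.
\end{thmc}

The next result says that the Levi-Civita connection survives in the limit. Hessians were known to converge weakly under a lower Ricci bound \cite{AH17}, and strongly under two-sided bounds without collapse \cite{Hon}. Curvature tensors converge weakly under a lower sectional bound without collapse \cite{LP}. Parallel translation depends nonlinearly on the connection, so that weak convergence does not suffice. Strong convergence of the connection in $L^1$ is proved here from a lower bound alone.

\begin{thmd}[Theorem \ref{stable} and Corollary \ref{stablegeod}]
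Let compact $\RCD(K,N)$ spaces $X_i$ converge to a compact space $X$ of the same essential dimension. If regular plans on the $X_i$, with uniform bounds, converge to a regular plan on $X$, then the parallel translations along them converge in probability. In particular, for non-collapsing closed manifolds of bounded diameter with Ricci curvature bounded below, Levi-Civita translation along geodesics converges in measure to a translation that depends only on the limit space.
\end{thmd}

For a single geodesic this fails even when the limit is a round sphere (Example \ref{smoothex}). It also fails under collapse (Example \ref{lens}). Finally, the questions of \cite{Sol} have the following answer at almost every point.

\begin{thme}[Theorem \ref{sasaki}]
Let closed manifolds $M_i$ with Ricci curvature bounded below converge without collapse to a compact space $X$, and let $\pi_\infty:E\to X$ be a limit of their Sasaki metrics. For almost every $x$ there is a norm preserving $1$-Lipschitz surjection $\Theta_x:T_xX\to\pi_\infty^{-1}(x)$. Over almost every geodesic, $\Theta(v)$ is joined to $\Theta(Pv)$ by a horizontal curve, for every initial vector $v$.
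\end{thme}

\tableofcontents

\section{Background}

Throughout, geodesics are minimizing and have constant speed. The letter $C$ denotes constants that may change from line to line.

\subsection{Alexandrov spaces and Petrunin's construction}

Let $X$ be a compact $n$-dimensional Alexandrov space of curvature $\ge\kappa$, with its Hausdorff measure, and put $c=d^2/2$. Write $\log_xy\in T_xX$ for the initial velocity of any geodesic $[0,1]\to X$ from $x$ to $y$. Every $v\in T_xX$ is the limit as $\eps\to0$ of vectors $\eps^{-1}\log_xx_\eps$. When a point $p$ is fixed, $\Phi_t(q)$ is the point at time $t$ on a geodesic $[0,1]\to X$ from $p$ to $q$. The following facts will be used.

\begin{itemize}
\item[(A1)] Almost every point is regular, that is, has tangent cone $\R^n$, and almost every pair is joined by a unique geodesic \cite{OS}. A geodesic with regular endpoints consists of regular points \cite{Pet98}.
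\item[(A2)] Toponogov's comparison holds \cite{BGP}. In particular,
\begin{align}
c(x,y')&\le c(x,y)-\la\log_yx,\log_yy'\ra+C\,d(y,y')^2,\label{semiconc}\\
d(\Phi_tq,\Phi_tq')&\le Cs^{-1}d(\Phi_sq,\Phi_sq')\qquad(0<s\le t\le1).\label{colip}
\end{align}
\item[(A3)] A semiconcave function has a second order expansion at almost every point \cite{Per,AB}. Applied to $c$ on $X\times X$, this gives for almost every $(x,y)$
\begin{equation}\label{taylor}
c(x',y')=c(x,y)-\la\log_xy,v\ra-\la\log_yx,w\ra+\tfrac12H(v,w)+o(|v|^2+|w|^2),
\end{equation}
where $v=\log_xx'$, $w=\log_yy'$, and
\begin{equation}\label{blocks}
H(v,w)=\la Av,v\ra-2\la Lv,w\ra+\la A'w,w\ra
\end{equation}
with $A,A'$ symmetric and $L:T_xX\to T_yX$ linear.
\end{itemize}

A pair of distinct regular points that is joined by a unique geodesic and satisfies \eqref{taylor} will be called a \emph{smooth pair}.

\begin{df}[Petrunin \cite{Pet98}; see {\cite[\S3.1]{Lott}}]\label{petdef}
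Let $\gamma:[a,b]\to X$ be a geodesic that extends beyond both endpoints, so that $T_{\gamma(t)}X=\R\times N_{\gamma(t)}$. Given scales $\eps_j\to0$, put
\begin{equation}\label{petL}
L_{s,t}v=\lim_{j\to\infty}\eps_j^{-1}\big(\log_{\gamma(t)}\exp_{\gamma(s)}\eps_jv\big)^\perp,\qquad v\in N_{\gamma(s)}.
\end{equation}
\emph{Petrunin's parallel translation} for these scales is the limit as $Q\to\infty$ of
\begin{equation}\label{petprod}
L_{t_{Q-1},t_Q}\circ\dots\circ L_{t_0,t_1},\qquad t_k=a+k(b-a)/Q.
\end{equation}
\end{df}

In general both limits are taken along subsequences, and directions that are not tangent to geodesics are handled by approximation. Neither point will cause ambiguity here. In Section \ref{sectwist} every normal direction is tangent to a geodesic. In Section \ref{secae} the limit \eqref{petL} is the same for all points with logarithm $\eps_jv+o(\eps_j)$.

\subsection{Calculus on $\RCD$ spaces}\label{rcdsec}

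Let $(X,d,\m)$ be a compact $\RCD(K,N)$ space, $N<\infty$, with $\m$ a probability measure of full support. It is doubling and satisfies a Poincar\'e inequality. There is an integer $n$, the \emph{essential dimension}, assumed positive, such that almost every point is \emph{regular}, in the sense that all its tangent cones are $\R^n$ \cite{BS}. Vector fields are sections of a measurable bundle of Euclidean spaces $T_xX$ of dimension $n$, spanned by gradients \cite{Gig,GP2}. The space is \emph{non-collapsed} if $\m$ is a multiple of $\mathcal H^N$, and then $n=N$. Alexandrov spaces are non-collapsed $\RCD$ spaces \cite{Pet11,ZZ}. For them $T_xX$ is the tangent cone, and gradients of Lipschitz functions are the pointwise ones almost everywhere.

Let $\D$ be the linear span of the images of Lipschitz functions under the heat flow at positive times. If $f\in\D$, then $f$ and $\Delta f$ are Lipschitz. The space $\D$ is dense in the domain $D(\Delta)$ for the graph norm, and each Lipschitz function in $D(\Delta)$ is a limit of equi-Lipschitz elements of $\D$. Write $G^{fh}=\la\nabla f,\nabla h\ra$, and write $G_u$ for the Gram matrix of the gradients of an $n$-tuple $u$.

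\begin{itemize}
\item[(R1)] Every $f\in D(\Delta)$ has a symmetric Hessian, and $\|\Hess f\|_2^2\le\|\Delta f\|_2^2-K\|\nabla f\|^2_2$. If $f,h\in D(\Delta)$ are Lipschitz, then $G^{fh}\in W^{1,2}$ and $\nabla G^{fh}=\Hess f(\nabla h)+\Hess h(\nabla f)$ \cite{Gig}.
\item[(R2)] For $f,h\in\D$ and bounded $\phi\in W^{1,2}$, one has $|\int\la\nabla G^{fh},\nabla\phi\ra|\le C\|\phi\|_\infty$. Here $C$ depends only on $K$ and the $W^{1,2}$ norms of $f,h,\Delta f,\Delta h$. This is Bochner's inequality \cite{Sav}, tested with $\|\phi\|_\infty\pm\phi$ and polarized.
\item[(R3)] If $x$ is regular and $\delta>0$, then for every small $r$ there is a Lipschitz $u\in D(\Delta)^n$ with
\[
\fint_{B_{3r}(x)}\big(|G_u-I|+r^2|\nabla G_u|^2\big)<\delta .
\]
One multiplies a harmonic splitting map \cite{BPS} by a good cut-off function \cite{MN}.
\end{itemize}

\begin{df}
A \emph{plan} with constant $\Lambda\ge1$ is a probability measure $\Pi$ on $\Lambda$-Lipschitz curves $\gamma:[0,1]\to X$ such that the law of $\gamma(t)$ is at most $\Lambda\m$ for every $t$. It is \emph{regular} if $\Pi$-almost every curve consists of regular points. The \emph{geodesic plan} is the law of the almost surely unique geodesic between two independent points with law $\m$.
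\end{df}

The geodesic plan is a plan because of the measure contraction property
\begin{equation}\label{mcp}
(\Phi_t)_*\m\le C(t)\,\m,\qquad C(\cdot)\text{ continuous on }(0,1],\quad C(1)=1.
\end{equation}

\begin{itemize}
\item[(R4)] The curves of a plan have velocities $\dot\gamma(t)\in T_{\gamma(t)}X$, of norm at most $\Lambda$, for almost every $(\gamma,t)$. Let $u\in W^{1,2}$ be defined pointwise as the limit of its averages. Then almost every $\gamma$ consists of Lebesgue points of $u$, and $u\circ\gamma$ is absolutely continuous with derivative $\la\nabla u,\dot\gamma\ra\in L^2(0,1)$. This uses that the non-Lebesgue points have zero capacity; see \cite[Chapters 7 and 9]{HKST}, \cite{AGS} and \cite[Theorem 2.3.18]{Gig}.
\end{itemize}

Fix a countable $\Q$-linear subspace $\F\subset\D$ that is dense in $D(\Delta)$, and such that $\{G_u:u\in\F^n\}$ is $W^{1,2}$-dense in $\{G_u:u\in\D^n\}$. It exists by separability. By (R1), the tuple in (R3) can be taken in $\F^n$.

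\subsection{Convergence of functions}\label{convsec}

Let $X_i\to X$ be a measured Gromov--Hausdorff convergent sequence of spaces as in Subsection \ref{rcdsec}, realized inside a compact metric space $Y$. Take random points $x_i$ and $x$, with laws $\m_i$ and $\m$, such that $x_i\to x$ almost surely. Functions $u_i$ on $X_i$ converge to $u$ in $L^p$ if $u_i(x_i)\to u(x)$ in $L^p$. Approximating $u$ by continuous functions on $Y$ shows that this does not depend on the random points, and that it persists for random points with laws at most $\Lambda\m_i$ and $\Lambda\m$. Convergence in $W^{1,2}$ means convergence in $L^2$ together with $\|\nabla u_i\|_2\to\|\nabla u\|_2$. The following facts are contained in \cite{AH17}.

\begin{itemize}
\item[(C1)] If $u_i\to u$ and $v_i\to v$ in $W^{1,2}$, then $\la\nabla u_i,\nabla v_i\ra\to\la\nabla u,\nabla v\ra$ in $L^1$. Distance functions from convergent points converge in $W^{1,2}$.
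\item[(C2)] Each $f\in\D(X)$ is the uniform and $W^{1,2}$ limit of equi-Lipschitz functions $f_i\in\D(X_i)$, such that $\Delta f_i$ is bounded in $W^{1,2}$ and converges to $\Delta f$ in $L^2$. One extends the Lipschitz initial data to $Y$ and runs the heat flow on $X_i$.
\end{itemize}

\section{Twisting a geodesic at all scales}\label{sectwist}

Let $(M,g)$ be closed, of dimension $n\ge3$, with $\sec>\kappa$. Take Fermi coordinates $(t,x)\in(-T,T)\times B_T^{n-1}$ around a short geodesic, the \emph{axis}. Here $T<1$ is so small that $g$ is close to the Euclidean metric $g_e$. Write $x=r\theta$ with $r=|x|$. Then $g=g_e+\Psi$, where
\begin{equation}\label{fermi}
\begin{gathered}
\Psi(\partial_r,\cdot)=0,\qquad |\Psi|+r|\partial\Psi|+r^2|\partial^2\Psi|\le C_0r^2,\\
\Psi(\partial_t,\partial_t)=-\la R_tx,x\ra+O(r^3),
\end{gathered}
\end{equation}
and $R_t$ is the Jacobi operator. Norms and derivatives of tensors refer to the Cartesian coordinates $(t,x)$. Put $C_1=2C_0$, and fix $a>0$ with
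\begin{equation}\label{asmall}
a<T/10,\qquad (C_1+|\kappa|)a^2\le1/32 .
\end{equation}

\subsection{The metrics}

For a parameter $\lambda\in[0,a]$ and for $0<r\le2a$, define
\[
\rho(r)=-\tfrac12\log(r^2+\lambda^2),\qquad
\eta(r)=\frac1{\rho(r)}-\frac1{\rho(0)},\qquad
\sigma(r)=\int_r^a\frac{\eta(u)}u\,du ,
\]
where $1/\rho(0)=0$ if $\lambda=0$. Uniformly in $\lambda$,
\begin{equation}\label{profile}
0\le\eta\le1/\rho\le1,\qquad \eta^2\le2r\eta'\le C\eta,\qquad \sigma\le2\rho .
\end{equation}
To see this, put $\zeta=r^2/(r^2+\lambda^2)$, so that $r\rho'=-\zeta$ and $r\eta'=\zeta/\rho^2$. If $r\ge\lambda$, then $\zeta\ge1/2$. If $r\le\lambda$, integration gives $\eta\le r^2/(2\lambda^2\rho^2)\le\zeta/\rho^2$. In both cases $\eta^2\le2\zeta/\rho^2$ and $\eta\le2\zeta$, and the latter gives $\sigma\le2\rho$. Finally, $u\eta'(u)$ is comparable to $r\eta'(r)$ for $u\in[r/2,r]$, whence $r\eta'\le C\eta$.

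Fix smooth cut-off functions with values in $[0,1]$. The function $\psi(t)$ equals $1$ on $[-2a,2a]$ and is supported in $(-3a,3a)$. The function $\chi(r)$ equals $1$ on $[0,a]$ and is supported in $[0,2a)$. Let $\bar\Omega:\R^2\to\mathfrak{so}(n-1)$ be any smooth map such that
\begin{equation}\label{slow}
\begin{gathered}
\bar\Omega(t,\sigma)=0\quad\text{if }\sigma\le0\text{ or }|t|\ge 3a/2,\\
|\partial_t^i\partial_\sigma^j\bar\Omega|\le1\quad\text{for }0\le i\le2,\ 1\le j\le2.
\end{gathered}
\end{equation}
For small $\delta>0$ put
\[
\varphi(t,r)=r-\delta\,\psi(t)^2\chi(r)\int_0^r\eta,\qquad \Omega(t,r)=\bar\Omega\big(t,\delta\sigma(r)\big),
\]
and define
\begin{equation}\label{metric}
\hat g=dt^2+dr^2+\varphi^2\,|d\theta+\Omega\theta\,dt|^2,\qquad g_\lambda=\hat g+\Psi .
\end{equation}
Outside $\{|t|<3a,\ r<2a\}$ one sets $\hat g=g_e$ in the chart, and $g_\lambda=g$ on $M$.

\begin{proposition}\label{curv}
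For all sufficiently small $\delta$, all $\lambda\in(0,a]$ and all $\bar\Omega$ satisfying \eqref{slow}, the metric $g_\lambda$ is smooth, $|g_\lambda-g|\le C\delta$, and $\sec(g_\lambda)>\kappa$. As $\lambda\to0$, it converges uniformly to the continuous metric $g_0$, which equals $g_e$ on the axis.
\end{proposition}

\begin{proof}
The constants below do not depend on $\delta$, $\lambda$ or $\bar\Omega$. By \eqref{profile} and \eqref{slow}, for $i\le2$,
\begin{equation}\label{Omegabd}
|\partial_t^i\Omega|\le2\delta\rho,\qquad r|\partial_t^i\partial_r\Omega|+r^2|\partial_r^2\Omega|\le C\delta\eta .
\end{equation}
In Cartesian coordinates,
\[
k:=\hat g-g_e=\Big(\frac{\varphi^2}{r^2}-1\Big)(|dx|^2-dr^2)+\frac{\varphi^2}{r^2}\big(2\la\Omega x,dx\ra\,dt+|\Omega x|^2dt^2\big).
\]
If $\lambda>0$, then $\eta$ and $\sigma$ are smooth functions of $r^2$ and $\eta(0)=0$, so $k$ is smooth. As $\lambda\to0$, the functions $\eta$ converge uniformly. So do the $r\Omega$, since they converge locally uniformly for $r>0$ and are bounded by $2\delta r\log(1/r)$. This proves the last assertion. From \eqref{profile} and \eqref{Omegabd} one also gets
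\begin{equation}\label{symbol}
|k|+r|\partial k|+r^2|\partial^2k|\le C\delta .
\end{equation}

The covariant curvature tensor of a metric is a constant coefficient expression in its second derivatives, plus a quadratic expression in its first derivatives contracted with its inverse. Hence \eqref{fermi} and \eqref{symbol} give
\[
|\Rm(g_\lambda)-\Rm(\hat g)-\Rm(g)|\le C\big(|\partial k||\partial\Psi|+|\Psi||\partial k|^2+|k||\partial\Psi|^2\big)\le C\delta .
\]
It is therefore enough to show that the curvature operator of $\hat g$ is at least $-C\delta$ where $r>0$. For $r\ge a$ this follows from \eqref{symbol}. Two regions remain.

\emph{The region $r<a$, $|t|>3a/2$.} Here $\Omega=0$, so $\hat g$ is a warped product over the flat $(t,r)$-plane. The eigenvalues of its curvature operator are $0$, those of $-\Hess\varphi/\varphi$, and, if $n>3$, the number $(1-|\nabla\varphi|^2)/\varphi^2$. For $\xi=\xi_1\partial_t+\xi_2\partial_r$,
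\begin{align*}
-\Hess\varphi(\xi,\xi)&=\delta\Big(\psi^2\eta'\xi_2^2+4\psi\psi'\eta\,\xi_1\xi_2+(\psi^2)''\xi_1^2\int_0^r\eta\Big)\\
&\ge-\delta\Big(\frac{4\psi'^2\eta^2}{\eta'}+Cr\Big)\xi_1^2\ \ge\ -C\delta r\,\xi_1^2,
\end{align*}
by \eqref{profile}. Also $1-|\nabla\varphi|^2\ge-(\partial_t\varphi)^2\ge-C\delta^2r^2$. Since $\varphi\ge r/2$, the bound follows.

\emph{The region $r<a$, $|t|<2a$.} Here the slices $t=\mathrm{const}$ all carry the metric $g_s=dr^2+\varphi(r)^2d\theta^2$. The eigenvalues of its curvature operator are $-\varphi''/\varphi\ge\delta\eta'/r$ and, if $n>3$, $(1-\varphi'^2)/\varphi^2\ge\delta\eta/r^2$. By \eqref{profile},
\begin{equation}\label{slice}
\Rm(g_s)\ge\frac{\delta\eta^2}{2r^2}.
\end{equation}
The slices are equidistant, with unit normal $\nu=\partial_t-W$, where $W=\Omega x$. Their second fundamental form is $\mathrm{II}=-\frac12\mathcal L_Wg_s$. Rotations are isometries of $g_s$, so only the $r$-dependence of $\Omega$ contributes:
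\[
\mathrm{II}=-\tfrac12(dr\otimes\omega+\omega\otimes dr),\qquad \omega=g_s\big((\partial_r\Omega)x,\cdot\big).
\]
By \eqref{Omegabd} and \eqref{symbol},
\[
|\mathrm{II}|+|\partial_t\mathrm{II}|+r|\nabla^{g_s}\mathrm{II}|\le C\delta\eta,\qquad |\mathcal L_W\mathrm{II}|\le C\delta^2\rho\eta\le C\delta^2 .
\]
Write a bivector as $\beta=\beta_1+\nu\wedge v$, with $\beta_1$ and $v$ tangent to the slice. The Gauss equation and \eqref{slice} control $\Rm(\beta_1,\beta_1)$. The Codazzi equation bounds the mixed term by $C|\nabla^{g_s}\mathrm{II}||\beta_1||v|$. The Riccati equation bounds the remaining term by $C(|\mathcal L_\nu\mathrm{II}|+|\mathrm{II}|^2)|v|^2$. Thus
\[
\Rm(\hat g)(\beta,\beta)\ge\frac{\delta\eta^2}{2r^2}|\beta_1|^2-C\frac{\delta\eta}{r}|\beta_1||v|-C\delta|\beta|^2\ge-C'\delta|\beta|^2 .\qedhere
\]
\end{proof}

\subsection{Distances near the axis}

Now choose $\bar\Omega$ so that, for every continuous $B:[-a,a]\to\mathfrak{so}(n-1)$, there are $\sigma_j\to\infty$ with $\bar\Omega(\cdot,\sigma_j)\to B$ uniformly on $[-a,a]$. To do so, take a sequence of smooth maps supported in $(-3a/2,3a/2)$ whose restrictions to $[-a,a]$ are dense, and interpolate between consecutive terms slowly enough for \eqref{slow} to hold.

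Fix a small $\delta$, take $\lambda=0$, and let $X=(M,g_0)$. By Proposition \ref{curv} it is an Alexandrov space of curvature $\ge\kappa$. All its points are regular, because $g_0$ is continuous.

In this case $\sigma(r)=\log(\rho(r)/\rho(a))$ is unbounded. Given $B$, define scales $\eps_j\to0$ by $\delta\sigma(\eps_j)=\sigma_j$. For any fixed $C\ge1$ and $r\le C\eps_j$,
\[
r|\Omega(t,r)-\Omega(t,\eps_j)|\le r\Big|\log\frac{\rho(r)}{\rho(\eps_j)}\Big|\le\frac{r|\log(r/\eps_j)|}{\rho(C\eps_j)}=o(\eps_j).
\]
Together with the bound on $\partial_t\Omega$ in \eqref{Omegabd}, this gives
\begin{equation}\label{frozen}
\Omega(t',r)x=B(t)x+o(\eps_j)\qquad\text{uniformly for }|t|\le a,\ \ r+|t'-t|\le C\eps_j .
\end{equation}

For $-a\le s<t\le a$ and $\ell=t-s$, consider the quadratic form
\[
I^B_{s,t}(v,w)=\min\Big\{\int_s^t\big(|\dot z+Bz|^2-\la Rz,z\ra\big)\ :\ z(s)=v,\ z(t)=w\Big\}.
\]
Let $O$ solve $\dot O=-BO$ with $O(-a)=I$. The substitution $z=Oy$ turns $|\dot z+Bz|$ into $|\dot y|$. Since $|y|^2\le2|y(s)|^2+2\ell\int|\dot y|^2$ and $C_1\ell^2\le1/8$, the minimum exists and
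\begin{equation}\label{Ilower}
\ell\, I^B_{s,t}\big(O(s)v,O(t)w\big)\ge(1-2C_1\ell^2)|v-w|^2-2C_1\ell^2|v|^2 .
\end{equation}
Testing with affine $y$ gives a matching upper bound, so that
\begin{equation}\label{Iapprox}
\big|\ell\, I^B_{s,t}\big(O(s)v,O(t)w\big)-|v-w|^2\big|\le C\ell^2(|v|^2+|w|^2).
\end{equation}

\begin{lem}\label{dist}
For all $v,w\in\R^{n-1}$,
\[
d\big((s,\eps_jv),(t,\eps_jw)\big)=\ell+\tfrac12\eps_j^2\,I^B_{s,t}(v,w)+o(\eps_j^2).
\]
\end{lem}

\begin{proof}
Write $\eps=\eps_j$. One has $\hat g=dt^2+|dx+\Omega x\,dt|_{g_s}^2$, and the slice metrics $g_s$ tend uniformly to the Euclidean one as $r\to0$. By \eqref{fermi} and \eqref{frozen}, the curve $u\mapsto(u,\eps z(u))$, with $z$ the minimizer, gives the upper bound.

For the lower bound, join the two points by a curve $\alpha(u)=(\alpha_0(u),x(u))$, $u\in[s,t]$, of constant speed $V$, whose length exceeds their distance by $o(\eps^2)$. Then $V\le1+C\eps^2$, and $\alpha$ stays in the chart by \eqref{asmall}. Since $\int\dot\alpha_0=\ell$,
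\begin{equation}\label{energy}
\ell(V^2-1)=\int(\dot\alpha_0-1)^2+\int|\dot x+\dot\alpha_0\Omega x|_{g_s}^2+\int\Psi(\dot\alpha,\dot\alpha).
\end{equation}
The second integrand is at least $\dot r^2$, because $\Omega$ is skew. The third is at most $2C_1r^2$ in absolute value, and $r^2\le2\eps^2|v|^2+2\ell\int\dot r^2$. Since $4C_1\ell^2\le1/2$, it follows that the first two integrals are $O(\eps^2)$. Hence $V^2-1=O(\eps^2)$, and $r+|\alpha_0(u)-u|=O(\eps)$ uniformly.

By \eqref{frozen}, the curves $x/\eps$ are then bounded in $W^{1,2}$. Along any subsequence, extract a further one on which they converge weakly and uniformly to some $z$. As $\dot\alpha_0\to1$ in $L^2$, the functions $(\dot x+\dot\alpha_0\Omega x)/\eps$ converge weakly to $\dot z+Bz$. By \eqref{fermi}, $\eps^{-2}\Psi(\dot\alpha,\dot\alpha)\to-\la Rz,z\ra$ in $L^1$. Lower semicontinuity in \eqref{energy} gives $\liminf\eps^{-2}\ell(V^2-1)\ge I^B_{s,t}(v,w)$, which is the lower bound.
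\end{proof}

Taking $v=w=0$ shows that $\gamma(t)=(t,0)$, $|t|\le a$, is a geodesic of $X$. Since $g_0(\partial_r,\cdot)=dr$, short radial segments are geodesics too. They meet each other and $\gamma$ at their Euclidean angles, because $g_0$ is continuous and Euclidean on the axis. Thus $N_{\gamma(t)}=\R^{n-1}$ and $\exp_{\gamma(t)}v=(t,v)$ for small $v$.

\begin{theorem}\label{counter}
The space $X$ and the geodesic $\gamma$ have properties \textup{(1)} and \textup{(2)} of Theorem A. More precisely, for every continuous $B:[-a,a]\to\mathfrak{so}(n-1)$ there is a sequence of scales with the following property. Between any two interior points of $\gamma$ both limits in Definition \ref{petdef} exist, and they yield the translation defined by $\dot z+Bz=0$.
\end{theorem}

\begin{proof}
Take the scales above. Write the quadratic form $\ell I^B_{s,t}$ as in \eqref{blocks}, with mixed term $L$. Apply \eqref{semiconc} to the points $x_j=(s,\eps_jv)$, $y=\gamma(t)$ and $y'=(t,\eps_jw)$. By Lemma \ref{dist},
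\[
\limsup_{j\to\infty}\big\la\eps_j^{-1}\log_yx_j-Lv,\,w\big\ra\le C|w|^2\qquad\text{for all }w\in\R^{n-1}.
\]
Replacing $w$ by small positive and negative multiples of itself shows that the limit \eqref{petL} exists and that $L_{s,t}=L$. By \eqref{Iapprox},
\[
|O(t)^{-1}L_{s,t}\,O(s)-I|\le C(t-s)^2 .
\]
Hence the products \eqref{petprod} over subdivisions of $[s,t]$ converge to $O(t)O(s)^{-1}$. Constant matrices $B$ already produce all of $SO(n-1)$, which proves (1).

Given unit vectors $v,w$, choose $B$ so that $O(t)O(s)^{-1}v=-w$. This is possible because $n\ge3$. Then \eqref{Ilower} gives $\ell I^B_{s,t}(v,w)\ge3-\frac14$, and Lemma \ref{dist} gives the first inequality in (2). The second holds because $I_\kappa(v,v)=-\kappa\ell/2$ and $|\kappa|\ell^2\le1/8$.
\end{proof}

\begin{exa}\label{smoothex}
Let $B$ be smooth and supported in $(-a,a)$, and choose instead $\bar\Omega(t,\sigma)=B(t)$ for all large $\sigma$. Given $\delta$, take $\lambda>0$ so small that $\Omega=B$ near the axis. Then $g_\lambda=dt^2+|dx+Bx\,dt|^2+O(r^2)$. The axis $|t|\le a$ is still a geodesic, by \eqref{energy}, and its parallel normal fields solve $\dot z+Bz=0$. Letting $\delta\to0$ gives smooth metrics with $\sec>\kappa$ that converge uniformly to $g$, while their parallel translations along the axis differ from that of $g$ by any prescribed rotation.
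\end{exa}

\section{Parallelism along almost every curve}\label{secexist}

In this section $X$ is a compact $\RCD(K,N)$ space of essential dimension $n$, and $\Pi$ is a plan on it.

\begin{df}\label{framedef}
A \emph{parallel frame} along $\Pi$ is a measurable family of linear isometries $\tau_t:T_{\gamma(t)}X\to\R^n$, defined for almost every $(\gamma,t)$, with the following property. For each $f\in\D$ and almost every $\gamma$, the curve $Z^f(t)=\tau_t\nabla f(\gamma(t))$ belongs to $W^{1,2}(0,1)$ and
\begin{equation}\label{parallel}
\dot Z^f=\tau_t\Hess f(\dot\gamma).
\end{equation}
\end{df}

By (R1) it suffices to check this for $f\in\F$. The curves $Z^f$ are always taken continuous. By (R4), almost surely $\la Z^f(t),Z^h(t)\ra=G^{fh}(\gamma(t))$ for all $t$. So for each fixed $t$ the rule $\tau_t\nabla f=Z^f(t)$ defines $\tau_t$ almost surely. The associated \emph{parallel translation} is $P_{s,t}=\tau_t^{-1}\tau_s$.

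The difficulty in solving \eqref{parallel} is that the gradients could degenerate at some time along each curve. Let $X'$ be the set of common Lebesgue points of the functions $G^{fh}$, $f,h\in\F$. For $x\in X'$, let $\rk(x)$ be the rank of the matrix $(G^{fh}(x))$. It equals $n$ almost everywhere, and therefore it is at most $n$ on $X'$.

\begin{proposition}\label{span}
For $\Pi$-almost every $\gamma$ and for every $t$, the point $\gamma(t)$ lies in $X'$, and it has rank $n$ if and only if it is regular.
\end{proposition}

\begin{proof}
The first assertion is (R4). Suppose that $\rk(x)=n$, and take $u\in\D^n$, made of real combinations of elements of $\F$, with $G_u(x)=I$. The rescalings of $u-u(x)$ are equi-Lipschitz and their Laplacians tend to zero. On any tangent cone at $x$ they subconverge, locally in $W^{1,2}$, to harmonic functions \cite{AH18}. These have orthonormal gradients, because $x$ is a Lebesgue point of $G_u$. So the cone splits off $\R^n$ \cite[Lemma 1.21]{ABS}. Its essential dimension is at most $n$ \cite{Kit}, so it is $\R^n$.

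It remains to show that almost no curve meets the set $\mathcal B$ of regular points of $X'$ of rank less than $n$. The covering argument follows the propagation estimates for splitting maps in \cite{BPS}. For a ball $B$ of radius $r$, put $\mu(B)=\m(B)/r$.

\begin{cla}
For each $x\in\mathcal B$ there is $r_x>0$ with the following property. If $r<r_x$, then any $S\subset\mathcal B\cap B_r(x)$ is covered by countably many balls $B_k$, centered in $S$ and of radii at most $r/2$, such that $\sum\mu(B_k)\le\frac12\mu(B_r(x))$.
\end{cla}

Take $u\in\F^n$ as in (R3), with $\delta$ small, and let $y\in S$. The matrix $G_u(y)$ is singular, whereas the average of $G_u$ over $B_r(y)$ is within $C\delta$ of $I$. Telescoping over the radii $r_j=2^{1-j}r$, the Poincar\'e inequality gives
\[
1\le C\sum_{j\ge0}r_j\Big(\fint_{B_{r_j}(y)}|\nabla G_u|^2\Big)^{1/2}.
\]
Hence the $j$-th term is at least $C^{-1}(r_j/r)^{1/2}$ for some $j$. For that $j$,
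\[
\mu(B_{r_j}(y))\le Cr\int_{B_{r_j}(y)}|\nabla G_u|^2 .
\]
Vitali's lemma and doubling now give a cover of $S$ by balls $B_k$, centered in $S$ and of radii at most $10r$, with
\[
\sum\mu(B_k)\le Cr\int_{B_{3r}(x)}|\nabla G_u|^2\le C\delta\,\mu(B_r(x)).
\]
A ball $B_k$ of radius greater than $r/2$ would satisfy $\mu(B_k)\ge C^{-1}\mu(B_r(x))$. For small $\delta$ there is no such ball, and the claim follows.

Cover $\mathcal B_l=\{x\in\mathcal B:r_x>1/l\}$ by finitely many balls centered in it and of radii less than $1/l$. Applying the claim repeatedly gives covers of $\mathcal B_l$ for which $\sum\mu(B_k)$ is arbitrarily small. A curve of the plan that meets a ball $B$ of radius $r\le1$ spends time at least $r/\Lambda$ in the doubled ball. Therefore
\begin{equation}\label{hit}
\Pi\{\gamma\text{ meets }B\}\le C\Lambda^2\mu(B),
\end{equation}
and almost no curve meets $\mathcal B_l$.
\end{proof}

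\begin{lem}\label{rigid}
Let $Z^f,\tilde Z^f\in W^{1,2}(0,1;\R^n)$, $f\in\F$, and suppose that the $Z^f(t)$ span $\R^n$ for every $t\in[0,1]$. Suppose that the two families have the same Gram matrix at $t=0$, and that $\la\dot Z^f,Z^h\ra=\la\dot{\tilde Z}^f,\tilde Z^h\ra$ almost everywhere for all $f,h$. Then $\tilde Z^f=OZ^f$ for a constant $O\in O(n)$.
\end{lem}

\begin{proof}
The Gram matrices agree at all times, so $\tilde Z^f(t)=O(t)Z^f(t)$ with $O(t)\in O(n)$. Near any time, $n$ fixed curves $Z^f$ form a basis, so $O$ is absolutely continuous. The hypothesis now reads $\la\dot OZ^f,OZ^h\ra=0$ for all $f,h$, whence $\dot O=0$.
\end{proof}

\begin{theorem}\label{exist}
A plan $\Pi$ is regular if and only if it has a parallel frame and any two of its parallel frames differ, along almost every curve, by a constant element of $O(n)$.
\end{theorem}

\begin{proof}
Let $\Pi$ be regular. By Proposition \ref{span}, almost every $\gamma$ has rank $n$ at all times. Uniqueness follows from Lemma \ref{rigid}, since $\la\dot Z^f,Z^h\ra=\Hess f(\dot\gamma,\nabla h)$ in any parallel frame.

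For existence, fix such a curve $\gamma$. For a finite sum $V=\sum a_f(t)\nabla f(\gamma(t))$, with $f\in\F$ and $a_f\in W^{1,2}$, put
\[
DV=\sum\big(\dot a_f\nabla f+a_f\Hess f(\dot\gamma)\big).
\]
By (R1) and (R4), the product of two such sums lies in $W^{1,2}$ and
\begin{equation}\label{leibniz}
\tfrac{d}{dt}\la V,W\ra=\la DV,W\ra+\la V,DW\ra .
\end{equation}
Divide $[0,1]$ into finitely many closed intervals, on each of which $G_u\circ\gamma$ is invertible for a single $u\in\F^n$. On one such interval, the Gram--Schmidt process gives orthonormal sums $e_1,\dots,e_n$. The matrix $\la De_j,e_k\ra$ is skew and square integrable. After rotating the $e_j$ by the solution of a linear differential equation, one has $De_j=0$. Then $\tau_t=(\la e_j,\cdot\ra)_j$ satisfies \eqref{parallel}, by \eqref{leibniz}.

At a common endpoint of two intervals, the two families $Z^f$ have the same Gram matrix. So they match after a constant orthogonal change, and this defines $\tau$ on $[0,1]$. Normalize $\tau_0$ to be a fixed measurable frame of $T_{\gamma(0)}X$. The intervals and the tuples can be chosen from countable sets, so $\tau$ is measurable.

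Conversely, suppose that $\Pi$ is not regular and has a parallel frame $\tau$. By Proposition \ref{span}, with positive probability the $Z^f(t)$, $f\in\F$, fail to span $\R^n$ at some time. The set of such times is closed, and almost surely it contains neither $0$ nor $1$. Let $t_0$ be the first of them. For $t>t_0$, compose $\tau_t$ with the reflection in the span of the $Z^f(t_0)$. The curves $Z^f$ stay continuous, so this is a parallel frame, and it is not a constant multiple of $\tau$.
\end{proof}

\begin{cor}\label{regplans}
The geodesic plan of an Alexandrov space is regular. So is every plan on a non-collapsed $\RCD(K,n)$ space without boundary, and in particular on a non-collapsed limit of closed manifolds with Ricci curvature bounded below.
\end{cor}

\begin{proof}
The first assertion is (A1). In the other cases the singular set has Hausdorff dimension at most $n-2$ \cite{CC,DPG}, and $\mu(B_r)\le Cr^{n-1}$. By \eqref{hit}, almost no curve meets it.
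\end{proof}

\begin{rem}\label{GPrem}
In \cite{GP} a parallel field is required to lie in the Sobolev closure of the test vector fields along $\Pi$. In a parallel frame, these include the maps $\mathbf 1_S(\gamma)\phi(t)Z^f(t)$, with $S$ Borel and $\phi$ Lipschitz, and the covariant derivative is the ordinary one. For a regular plan the $Z^f(t)$ span $\R^n$ at all times, so these maps span a dense subspace of $L^2(\Pi;W^{1,2}(0,1;\R^n))$. Thus $P$ is a parallel transport in the sense of \cite{GP}. Along flows it is then also that of \cite{CGP}, whose uniqueness class contains the one of \cite{GP}.
\end{rem}

\section{On the uniqueness of Petrunin's translation}\label{secae}

In this section $X$ is a compact $n$-dimensional Alexandrov space of curvature $\ge\kappa$, $\Pi$ is its geodesic plan, and $\tau$ is a parallel frame along $\Pi$. Write $p=\gamma(0)$ and $q=\gamma(1)$. By \eqref{mcp}, used once at each end, for $0\le s<t\le1$
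\begin{equation}\label{pairs}
\text{the law of }(\gamma(s),\gamma(t))\text{ is at most }C(t)\,C(1-s/t)\ \m\otimes\m .
\end{equation}
In particular, this pair is almost surely smooth.

\subsection{Smooth pairs}

\begin{lem}\label{pair}
Let $(x,y)$ be a smooth pair at distance $D$, and let $e,e'$ be the unit tangents at $x,y$ of the geodesic from $x$ to $y$. In the notation of \eqref{blocks}:
\begin{enumerate}
\item $\log_yx'=\log_yx+L\log_xx'+o(d(x,x'))$, for any choice of the logarithms;
\item $L$ is invertible, $Le=e'$, $L^Te'=e$, $Ae=e$ and $A'e'=e'$;
\item if $D$ is small, then on the normal spaces
\[
A,A'\le1-\tfrac13\kappa D^2+CD^4,\qquad L^TL\ge1+\tfrac13\kappa D^2-CD^4,
\]
where $C$ and the smallness of $D$ depend only on $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Compute $c(x',y')-c(x',y)$ by \eqref{taylor}, and bound it by \eqref{semiconc}. This gives
\[
\la\log_yx'-\log_yx-Lv,\,w\ra\le C|w|^2+o(|v|^2).
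\]
Take $|w|=\eps|v|$, with $w$ at an angle of at most $\pi/3$ from the first factor. Letting $v\to0$ and then $\eps\to0$ proves (1). Moving $x'$ along the geodesic gives $Le=e'$, and by symmetry $L^Te'=e$.

By hinge comparison at $x$, the form $A$ is at most the Hessian of $c$ in the model space of curvature $\kappa$, with equality in the direction $e$. This gives $Ae=e$ and the bound on $A$, and likewise for $A'$. By hinge comparison at $y$ and (1), a normal vector satisfies $|v|\le D^{-1}\mathrm{sn}_\kappa(D)|Lv|$, where $\mathrm{sn}_\kappa(D)=D-\kappa D^3/6+\dots$ is the model sine function. This gives the remaining assertions.
\end{proof}

By (1), at a smooth pair the map \eqref{petL} is the normal part of $L$, for every sequence of scales. From now on $H_{s,t}$, $A_{s,t}$ and $L_{s,t}$ denote the terms of \eqref{blocks} for the pair $(\gamma(s),\gamma(t))$, and $U_t$ is the Hessian of $c(p,\cdot)/t$ at $\gamma(t)$.

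\begin{lem}\label{riccati}
Let $0<s<t\le1$ and $h=t-s$. Suppose that any two of the points $p,\gamma(s),\gamma(t)$ form a smooth pair. Then, for all $v,w$,
\begin{equation}\label{ric}
\la U_tw,w\ra\le\la U_sv,v\ra+h^{-1}H_{s,t}(v,w).
\end{equation}
Moreover, $S=hU_s+A_{s,t}$ is positive definite, and $\Phi_{s/t}$ is differentiable at $\gamma(t)$ with differential $S^{-1}L_{s,t}^T$.
\end{lem}

\begin{proof}
The function $c(p,x)/s+c(x,y)/h-c(p,y)/t$ is nonnegative, and it vanishes when $x=\Phi_{s/t}(y)$. So its Hessian $\mathcal Q(v,w)$ at $(\gamma(s),\gamma(t))$ is nonnegative, which is \eqref{ric}. In particular $S\ge0$. If $Sv=0$, nonnegativity forces $L_{s,t}v=0$, and so $v=0$. Completing the square gives
\[
\mathcal Q(v,w)\ge C^{-1}|v-S^{-1}L_{s,t}^Tw|^2 .
\]
If $y\to\gamma(t)$, then $x=\Phi_{s/t}(y)\to\gamma(s)$, by uniqueness of the geodesic. The logarithms $v,w$ of $x,y$ therefore satisfy $\mathcal Q(v,w)=o(|v|^2+|w|^2)$, and the last assertion follows.
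\end{proof}

\subsection{Jacobi fields}

Fix rational numbers $0<a<b<1$. By Lemma \ref{riccati}, for almost every $\gamma$ the differential $J_t$ of $\Phi_t$ at $q$ exists and is invertible for every rational $t$ and for almost every $t$ in $(0,1)$. The next lemma links these Jacobi fields with the parallel frame. It is a counterpart of the formula for the derivative of the differential of a flow in \cite{CGP}.

\begin{lem}\label{jacobi}
For almost every $\gamma$ there is a square integrable family $\mathbf U(t)$, $t\in[a,b]$, of symmetric matrices such that $\tau_tJ_t$ agrees, at every rational $t\in[a,b]$, with a solution of $\dot{\mathbf J}=\mathbf U\mathbf J$.
\end{lem}

\begin{proof}
By Fubini's theorem one may fix a typical $p$. The function
\[
x\mapsto\max_y\Big(b\,c(p,y)-\frac b{1-b}\,c(x,y)\Big)
\]
is at most $c(p,\cdot)$, with equality on $\Phi_r(X)$ for all $r\le b$. Its Laplacian is bounded below, and that of $c(p,\cdot)$ is bounded above. By Gigli and Mosconi \cite{GM}, the solution $\beta$ of the double obstacle problem between these two functions is Lipschitz and has bounded Laplacian. By \eqref{mcp} and the locality of gradients, $\nabla\beta(\gamma(r))=r\dot\gamma(r)$ for almost every $q$ and almost every $r\le b$.

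Fix $t\in[a,b]$ for which $J_t$ exists at almost every $q$, and write $\mathcal I[k](q)=\int_a^tk(\Phi_rq)\,dr/r$. By \eqref{mcp}, the operator $\mathcal I$ is bounded on $L^2$. For $f\in\F$ the function $k=\la\nabla f,\nabla\beta\ra$ lies in $W^{1,2}$, and almost everywhere
\[
f\circ\Phi_t-f\circ\Phi_a=\mathcal I[k].
\]
This identity may be differentiated under the integral sign. That is, for almost every $q$ and all $w\in T_qX$,
\begin{equation}\label{diffint}
\la\nabla f,J_tw\ra-\la\nabla f,J_aw\ra=\int_a^t\la\nabla k,J_rw\ra\frac{dr}r .
\end{equation}

Indeed, since $\Phi_a$ is differentiable at $q$, \eqref{colip} gives $d(\Phi_rq,\Phi_rq')\le C_q\,d(q,q')$ for all $r\ge a$ and all $q'$ near $q$. Take Lipschitz functions $k_j\to k$ in $W^{1,2}$. By dominated convergence, the differential of $\mathcal I[k_j]$ at almost every $q$ is the right side of \eqref{diffint} with $k_j$ in place of $k$. The Poincar\'e inequality and the maximal theorem \cite[Chapter 8]{HKST} give functions $g_j\to0$ in $L^2$ such that, off a null set,
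\[
|(k-k_j)(x)-(k-k_j)(x')|\le d(x,x')\big(g_j(x)+g_j(x')\big).
\]
Hence, for almost every $q$ and almost every $q'$ near it,
\[
\big|\mathcal I[k-k_j](q)-\mathcal I[k-k_j](q')\big|\le C_q\,d(q,q')\big(\mathcal I[g_j](q)+\mathcal I[g_j](q')\big).
\]
So at a point of approximate continuity of $\mathcal I[g_j]$, the differentials of $f\circ\Phi_t-f\circ\Phi_a$ and of $\mathcal I[k_j]$ differ by at most $2C_q\mathcal I[g_j](q)$. Along a subsequence, both $\mathcal I[g_j]$ and $\mathcal I[|\nabla(k-k_j)|]$ tend to zero almost everywhere. This proves \eqref{diffint}.

For almost every $q$, the identity \eqref{diffint} thus holds at all rational times and at almost all times. Put $\mathbf J(r)=\tau_rJ_r$ and $\mathbf U(r)=r^{-1}\tau_r\Hess\beta\,\tau_r^{-1}$. The matrices $\mathbf U$ are symmetric, and they are square integrable for almost every $q$. By (R1) and \eqref{parallel}, the identity becomes
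\[
\la Z^f,\mathbf Jw\ra\Big|_a^t=\int_a^t\big(\la\dot Z^f,\mathbf Jw\ra+\la Z^f,\mathbf U\mathbf Jw\ra\big)\,dr .
\]
Near each time, $n$ of the curves $Z^f$ form an absolutely continuous basis, by Proposition \ref{span}. Solving for $\mathbf J$ in that basis gives the lemma.
\end{proof}

\subsection{Convergence of the construction}

\begin{theorem}\label{aeunique}
For almost every $(x,y)\in X\times X$ the geodesic from $x$ to $y$ extends beyond both endpoints, and the following hold along it.
\begin{enumerate}
\item The maps \eqref{petL} occurring in \eqref{petprod} exist and do not depend on the scales. The products \eqref{petprod} equal $P+O(1/Q)$, where $P$ is the parallel translation of Theorem \ref{exist}.
\item With $\ell=d(x,y)$, unit tangents $e,e'$ at the endpoints, $v=\log_xx'$ and $w=\log_yy'$,
\[
d(x',y')\le\ell-\la v,e\ra+\la w,e'\ra+I_\kappa(v^\perp,P^{-1}w^\perp)+o(|v|^2+|w|^2).
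\]
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to treat $(x,y)=(\gamma(a),\gamma(b))$ for $\Pi$-almost every $\gamma$, with $P=P_{a,b}$. Indeed, by \eqref{pairs} the pairs obtained in this way fill a set whose measure tends to $1$ as $a\to0$ and $b\to1$. The law of the reparametrized segments $\gamma|_{[a,b]}$ is a plan dominated by a multiple of $\Pi$. So, by uniqueness, $P_{a,b}$ is almost surely the translation that $\Pi$ assigns to the segment.

Let $h=(b-a)/Q$ and $t_k=a+kh$. Let $L_k$ and $U_k$ be the matrices of $L_{t_k,t_{k+1}}$ and $U_{t_k}$ in the frame $\tau$. Constants may now depend on $\gamma$, $a$ and $b$, but not on $Q$. Assertion (1) follows from Lemma \ref{pair} and the estimate
\begin{equation}\label{sum}
\sum_k|L_k-I|\le Ch ,
\end{equation}
which is proved in two steps.

\emph{The $L_k$ are nearly orthogonal} (compare \cite[Lemma 1.8]{Pet98}). By Lemma \ref{pair} there is $C_0$ such that, with $\vartheta=1-C_0h^2$, one has $E_k:=L_k^TL_k-\vartheta I\ge0$, and both diagonal blocks of $H_{t_k,t_{k+1}}$ are at most $1+C_0h^2$. By \eqref{semiconc}, $U_k\le C_1$ for some $C_1>0$. Put $v=L_k^Tw$ in \eqref{ric} and take the trace in $w$:
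\begin{align*}
\tr U_{k+1}&\le\tr(U_kL_k^TL_k)+h^{-1}\big((1+C_0h^2)n-\vartheta\tr L_k^TL_k\big)\\
&\le\vartheta\tr U_k+(C_1-\vartheta/h)\tr E_k+3nC_0h .
\end{align*}
For small $h$, the numbers $y_k=nC_1-\tr U_k\ge0$ therefore satisfy
\[
y_{k+1}\ge\vartheta y_k+\frac{\tr E_k}{2h}-Ch .
\]
Now $\vartheta^Q\ge1/2$, and $y_Q=nC_1-\tr U_b$ does not depend on $Q$. Hence $\sum\tr E_k\le Ch$, and so the numbers $\delta_k=|L_kL_k^T-I|$ satisfy $\sum\delta_k\le Ch$.

\emph{The $L_k$ hardly rotate.} Let $\mu_k=\int_{t_k}^{t_{k+1}}|\mathbf U|$. By the Cauchy--Schwarz inequality, $\sum\mu_k^2\le Ch$. Let $M_k$ be the matrix of the differential of $\Phi_{t_k/t_{k+1}}$ at $\gamma(t_{k+1})$. By the chain rule and Lemma \ref{jacobi},
\[
M_k=\mathbf J(t_k)\mathbf J(t_{k+1})^{-1}=B_k+O(\mu_k^2),\qquad B_k=I-\int_{t_k}^{t_{k+1}}\mathbf U ,
\]
and $B_k$ is symmetric. By Lemma \ref{riccati}, $L_k^T=S_kM_k$ with $S_k$ symmetric and positive definite. Thus
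\[
S_k^{-2}=M_k(L_kL_k^T)^{-1}M_k^T=B_k^2+O(\delta_k+\mu_k^2).
\]
The positive square root is Lipschitz near $I$, so $S_k^{-1}=B_k+O(\delta_k+\mu_k^2)$. Therefore $L_k^T=S_kM_k=I+O(\delta_k+\mu_k^2)$, which proves \eqref{sum}.

For (2), use the inequality $c(x_0,x_Q)\le Q\sum c(x_k,x_{k+1})$, which is an equality at the points $\gamma(t_k)$. It gives
\[
H_{a,b}(v_0,v_Q)\le Q\sum_k H_{t_k,t_{k+1}}(v_k,v_{k+1}).
\]
Put $D=\ell/Q$. For bounded normal vectors, Lemma \ref{pair} gives
\[
H_{t_k,t_{k+1}}(v_k,v_{k+1})\le|L_kv_k-v_{k+1}|^2-\tfrac13\kappa D^2\big(2|v_k|^2+|v_{k+1}|^2\big)+CD^4 .
\]
Given normal vectors $\xi,\xi'$ at $x$, take $v_k=L_{k-1}\cdots L_0\big(\xi+\frac kQ(\xi'-\xi)\big)$ and let $Q\to\infty$. By \eqref{sum},
\[
H_{a,b}(\xi,P\xi')\le|\xi-\xi'|^2-\kappa\ell^2\int_0^1|\xi+u(\xi'-\xi)|^2du=2\ell\,I_\kappa(\xi,\xi').
\]
On the other hand, \eqref{taylor} and Lemma \ref{pair}(2) give
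\[
d(x',y')^2=\big(\ell-\la v,e\ra+\la w,e'\ra\big)^2+H_{a,b}(v^\perp,w^\perp)+o(|v|^2+|w|^2).
\]
Taking square roots proves (2).
\end{proof}

\section{Gromov--Hausdorff convergence of parallel translation}

\subsection{Convergence of the connection}

Let $X_i\to X$ be as in Subsection \ref{convsec}, and suppose that all these spaces have the same essential dimension $n$. For each $f\in\F=\F(X)$ fix approximations $f_i$ as in (C2).

Say that vector fields $V_i$ on $X_i$ \emph{converge} to $V$ if for every $\eps>0$ there are finitely many Lipschitz functions $\phi^k$ on $Y$, and $f^k\in\F$, such that
\[
\Big\|V-\sum\phi^k\nabla f^k\Big\|_1<\eps,\qquad\limsup_{i\to\infty}\Big\|V_i-\sum\phi^k\nabla f^k_i\Big\|_1<\eps .
\]
By (C1), this implies that $\la V_i,\nabla f_i\ra\to\la V,\nabla f\ra$ in $L^1$ for $f\in\F$. Also, if $a_i\to a$ in $L^1$, then $a_i\nabla f_i$ converges to $a\nabla f$.

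\begin{proposition}\label{hessconv}
For $f,h\in\F$, the fields $V_i=\Hess f_i(\nabla h_i)$ converge to $V=\Hess f(\nabla h)$.
\end{proposition}

\begin{proof}
The functions $v_i=\la\nabla f_i,\nabla h_i\ra$ are bounded in $L^\infty$ and in $W^{1,2}$, and they converge in $L^2$ to $v=G^{fh}$. The first step is to show that $\nabla v_i$ converges to $\nabla v$, by the truncation argument of Boccardo and Murat \cite{BM}.

Take $\phi\in\F$ with $\|v-\phi\|_{W^{1,2}}<\eps^2<1$. Put $z_i=v_i-\phi_i$ and $z=v-\phi$, and let $\bar z_i,\bar z$ be their truncations to $[-\eps,\eps]$. By (R2) and (C2),
\[
\int_{\{|z_i|<\eps\}}|\nabla z_i|^2=\int\la\nabla v_i,\nabla\bar z_i\ra+\int\bar z_i\,\Delta\phi_i\le C\eps+\int\bar z\,\Delta\phi+o(1).
\]
The last integral equals $-\int\la\nabla\bar z,\nabla\phi\ra$, which is at most $C\eps^2$. The set $\{|z_i|\ge\eps\}$ has measure at most $\eps^2+o(1)$, and $\limsup\|\nabla z_i\|_2\le C$. Hence $\limsup\|\nabla z_i\|_1\le C\sqrt\eps$, as required.

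By (R1), for any $u\in\F$,
\[
2\la V,\nabla u\ra=\la\nabla G^{fh},\nabla u\ra+\la\nabla G^{fu},\nabla h\ra-\la\nabla G^{hu},\nabla f\ra ,
\]
and likewise on $X_i$. So the first step gives $\la V_i,\nabla u_i\ra\to\la V,\nabla u\ra$ in $L^1$.

It remains to see that these components control all of $V_i$, and here the equality of dimensions is used. For $u\in\F^n$, Cramer's rule in the $n$-dimensional fibers gives
\[
(\det G_{u_i})\,V_i=\sum_{j,k}(\adj G_{u_i})_{jk}\la V_i,\nabla u_i^j\ra\nabla u_i^k .
\]
Let $D_i$ be the sum of the $\det G_{u_i}$ over a finite set of tuples $u$, and let $D$ be the corresponding sum on $X$. It follows that $D_iV_i/(D_i+\eps)$ converges to $DV/(D+\eps)$ for every $\eps>0$. Since $V_i$ is bounded in $L^2$,
\[
\limsup_{i\to\infty}\Big\|V_i-\frac{D_iV_i}{D_i+\eps}\Big\|_1\le C\Big\|\frac\eps{D+\eps}\Big\|_2 ,
\]
and the same bound holds for $V$. The rank on $X$ is $n$ almost everywhere. So the right side becomes arbitrarily small if one takes first enough tuples and then $\eps$ small.
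\end{proof}

\begin{theorem}\label{stable}
Let $\Pi_i$ be regular plans on $X_i$, with a common constant $\Lambda$, that converge weakly to a regular plan $\Pi$ on $X$. Realize them in any way as the laws of random curves such that $\gamma_i\to\gamma$ uniformly, almost surely. If $u_i\to u$ and $v_i\to v$ in $W^{1,2}$, then for all $s,t\in[0,1]$
\[
\big\la P^i_{s,t}\nabla u_i(\gamma_i(s)),\nabla v_i(\gamma_i(t))\big\ra\longrightarrow\big\la P_{s,t}\nabla u(\gamma(s)),\nabla v(\gamma(t))\big\ra
\]
in probability.
\end{theorem}

\begin{proof}
By (C1), $\|\nabla u_i-\nabla f_i\|_2\to\|\nabla u-\nabla f\|_2$ for $f\in\F$. As $\F$ is dense, it suffices to prove that, for $f,h\in\F$,
\begin{equation}\label{goal}
\la Z_i^f(s),Z_i^h(t)\ra\to\la Z^f(s),Z^h(t)\ra\quad\text{in probability},
\end{equation}
where $Z_i^f(t)=\tau_t^i\nabla f_i(\gamma_i(t))$.

If $V_i$ converges to $V$, then $\int_0^t\la V_i,\dot\gamma_i\ra\to\int_0^t\la V,\dot\gamma\ra$ uniformly in $t$, in probability. Indeed, for $V_i=\phi\nabla f_i$ these are the Stieltjes integrals $\int\phi(\gamma_i)\,d(f_i\circ\gamma_i)$ of equi-Lipschitz, uniformly convergent functions. An error of size $\eps$ in $L^1$ contributes at most $\Lambda^2\eps$ in expectation. By Proposition \ref{hessconv}, \eqref{parallel} and the symmetry of the Hessian, it follows that
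\[
\int_0^t\la\dot Z_i^f,Z_i^h\ra\to\int_0^t\la\dot Z^f,Z^h\ra
\]
uniformly in $t$, in probability. By (C1), the Gram matrices at time $0$ converge in probability too. Since \eqref{goal} can be tested on subsequences, one may assume that all these convergences are almost sure.

By (R1) there are weights $c_f>0$ such that $\mathcal E_i=\sum_{f\in\F}c_f\|Z_i^f\|^2_{W^{1,2}}$ has bounded expectation. Fix a typical outcome, and a subsequence along which $\mathcal E_i$ is bounded. Along a further subsequence, every $Z_i^f$ converges weakly and uniformly to some $\tilde Z^f$. By Proposition \ref{span} and the previous paragraph, Lemma \ref{rigid} applies. So $\tilde Z^f=OZ^f$ for a constant $O\in O(n)$, and the two sides of \eqref{goal} have the same limit along this subsequence.

Thus, for each $R$, their difference multiplied by $\mathbf 1_{\{\mathcal E_i\le R\}}$ tends to zero almost surely. The event $\{\mathcal E_i>R\}$ has probability at most $C/R$, and \eqref{goal} follows.
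\end{proof}

\begin{cor}\label{stablegeod}
Let $X_i$ be closed $n$-manifolds with Ricci curvature uniformly bounded below, or $n$-dimensional Alexandrov spaces with curvature uniformly bounded below, converging without collapse to a compact space $X$. Then Theorem \ref{stable} applies to their geodesic plans, and one may take for $u_i,v_i$ the distance functions from convergent points.
\end{cor}

\begin{proof}
The volume measures converge \cite{CC,DPG}, and the plans are regular by Corollary \ref{regplans}. Any weak limit of the geodesic plans is carried by geodesics with independent endpoints of law $\m$. So it is the geodesic plan of $X$.
\end{proof}

On a manifold, $P$ is Levi-Civita translation, by uniqueness. With Theorem \ref{aeunique}, this shows that Petrunin's translation on a non-collapsed limit with sectional curvature bounded below is the limit in measure of the Levi-Civita translations, for every approximating sequence.

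\begin{exa}\label{lens}
The equality of dimensions cannot be dropped. The lens spaces $S^3/\mathbb Z_k$ collapse along the Hopf fibers to the $2$-sphere of radius $1/2$. Along a horizontal geodesic of length $\ell$, parallel translation turns the horizontal unit normal towards the fiber by the angle $\ell$. Its horizontal component is thus $\cos\ell$, whereas in the limit space the unit normal is parallel.
\end{exa}

\subsection{Limits of Sasaki metrics}

Let $M_i\to X$ be manifolds as in Corollary \ref{stablegeod}. Give $TM_i$ the Sasaki metric, in which a vector field $V$ along a curve $\alpha$ has speed $(|\dot\alpha|^2+|\nabla_{\dot\alpha}V|^2)^{1/2}$. By \cite[Theorems A and B]{Sol}, a subsequence converges to a space $E$, and the projections, zero sections and norms converge with it. Let $\pi_\infty:E\to X$ and $\mu_\infty:E\to\R$ be the limits of the projections and of the norms.

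\begin{theorem}\label{sasaki}
For almost every $x\in X$ there is a $1$-Lipschitz surjection $\Theta_x:T_xX\to\pi_\infty^{-1}(x)$, with $\mu_\infty(\Theta_xv)=|v|$, such that the following holds. For almost every geodesic $\gamma$ and every $v\in T_{\gamma(0)}X$, there is a horizontal curve over $\gamma$ from $\Theta_{\gamma(0)}v$ to $\Theta_{\gamma(1)}P_{0,1}v$.
\end{theorem}

\begin{proof}
Realize the convergence $TM_i\to E$ inside a proper metric space $\mathcal Y$. For $f\in\F$, the sections $\nabla f_i:M_i\to\mathcal Y$ take values in a fixed compact set. For $y\in\mathcal Y$, the function $d(y,\nabla f_i)$ has gradient at most $1+|\Hess f_i|$, so it is bounded in $W^{1,2}$. Apply the Rellich theorem \cite{AH17}, for all $f\in\F$ and a countable dense set of points $y$. Along a subsequence this gives measurable maps $\sigma_f:X\to E$ such that $\nabla f_i(x_i)\to\sigma_f(x)$ in probability, for random points $x_i\to x$ as in Subsection \ref{convsec}.

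The Sasaki distance within a fiber is at most the Euclidean one, so $d(\sigma_f,\sigma_h)\le|\nabla f-\nabla h|$ almost everywhere. The vectors $\nabla f(x)$, $f\in\F$, are dense in $T_xX$ for almost every $x$. Hence $\nabla f(x)\mapsto\sigma_f(x)$ extends to a $1$-Lipschitz map $\Theta_x$.

Take random geodesics $\gamma_i\to\gamma$ realizing the geodesic plans. Pass to a subsequence along which, almost surely, the sections $\nabla f_i$ and their Gram matrices converge at both endpoints, and \eqref{goal} holds for $s=0$, $t=1$. Let $x_i\to x$ be either endpoint. Since the Gram matrices converge, there are linear isometries $\iota_i:T_xX\to T_{x_i}M_i$ with $\iota_i\nabla f(x)-\nabla f_i(x_i)\to0$ for all $f\in\F$. Thus $\Theta_xv=\lim\iota_iv$ for every $v$. It follows that $\Theta_x$ maps into $\pi_\infty^{-1}(x)$ and preserves norms.

Any point of $\pi_\infty^{-1}(x)$ is a limit of bounded vectors whose base points tend to $x$. Translating these along short geodesics, one may take the base points to be the $x_i$. So $\Theta_x$ is onto.

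Finally, \eqref{goal} says that $P^i_{0,1}\iota_iv-\iota_iP_{0,1}v\to0$. The parallel field along $\gamma_i$ that starts at $\iota_iv$ is a curve in $TM_i$ with the same speed as $\gamma_i$. These curves subconverge to a lift of $\gamma$ that joins $\Theta_{\gamma(0)}v$ to $\Theta_{\gamma(1)}P_{0,1}v$ and is no longer than $\gamma$. Since $\pi_\infty$ is $1$-Lipschitz, this lift is horizontal.
\end{proof}

\end{document}
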